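\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\Qb{\overline{\mathbf{Q}}}
\def\PP{\mathbf{P}^1}
\def\E{\mathbf{E}}
\def\hh{\hat h}
\def\ord{\mathrm{ord}\,}
\def\const{\mathrm{const}}
\begin{document}
\title{Tangencies between algebraic varieties\\ and graphs of iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
For non-constant rational functions $f$ and $g$ with $\deg f\geq2$, the
multiple roots of all non-trivial equations $f^n=g$ form a finite set.
We prove this, and a transversality theorem for periodic subvarieties of
$(\PP)^r$ in every dimension.
\end{abstract}

Let $f$ be a rational function of degree $d\geq 2$, acting on the Riemann
sphere $\PP$, and let $f^n$ be its $n$-th iterate. Given another rational
function $g$, we call $z\in\PP$ a multiple root of the equation $f^n=g$ if
the graphs of $f^n$ and $g$ in $\PP\times\PP$ meet over $z$ and are tangent
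there.
\vspace{.1in}

\noindent
{\bf Theorem 1.} {\em Let $f,g\in\C(z)$, $\deg f\geq2$, $\deg g\geq1$.
There is a finite set which contains the multiple roots of $f^n=g$ for
every $n$ such that $f^n\not\equiv g$.}
\vspace{.1in}

For $g(z)=z$ this is Fatou's theorem that $f$ has finitely many parabolic
cycles, which we use in the proof. Constant $g$ must be excluded, as the
example $f(z)=z^2+1$, $g=1$ shows.

A rational function is exceptional if it is conjugate to $z^{\pm d}$, to a
Chebyshev polynomial up to sign, or to a Latt\`es map. Let
$\Phi=(f_1,\ldots,f_r)$ act on $(\PP)^r$ coordinatewise. An irreducible
subvariety $W$ is periodic if $\Phi^n(W)=W$ for some $n\geq1$, and
preperiodic if some $\Phi^m(W)$ is periodic. For example, the graph of
$f^n$ is periodic for $(f,f)$.
\vspace{.1in}

\noindent
{\bf Theorem 2.} {\em Let $f_1,\ldots,f_r\in\Qb(z)$ be non-exceptional
functions of degree $d\geq2$. Let $V\subset(\PP)^r$ be an irreducible
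variety over $\Qb$ of dimension $k$, $0<k<r$, which lies in no preperiodic
hypersurface, and whose projection to any $k$ coordinates is dominant.
Then there is a proper Zariski closed subset $V_0\subset V$ with the
following property. If an algebraic point $p\in V\setminus V_0$ lies on a
periodic subvariety $W$ of codimension $k$, then $V$ and $W$ are smooth and
transversal at $p$.}
\vspace{.1in}

In particular, a curve as in Theorem 2 is tangent to periodic hypersurfaces
at only finitely many points.

Both results come from a law of large numbers for Galois conjugates. Let
$\|f'\|$ be the norm of the derivative in the spherical metric, and
$\mu=\mu_f$ the measure of maximal entropy. This measure is ergodic, its
support is the Julia set $J_f$, its local potentials are H\"older
continuous, and $f^*\mu=d\cdot\mu$. By Ruelle's inequality,
$$\chi=\int\log\|f'\|\,d\mu\geq\tfrac12\log d.$$
For $f\in\Qb(z)$, the canonical height $\hh=\hh_f$ differs from the Weil
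height $h$ by a bounded function, satisfies $\hh\circ f=d\,\hh$, and
vanishes exactly at the preperiodic points \cite{CS}.
\vspace{.1in}

\noindent
{\bf Theorem 3.} {\em Let $f$ be defined over a number field $K\subset\C$,
and let $B,\epsilon>0$. The following holds for all $n\geq
n_0(f,K,B,\epsilon)$. If $x\in\PP(\Qb)$ is not a critical point of $f^n$
and $0<\hh(f^n(x))\leq B$, then
$$\left|\frac1n\log\|(f^n)'(x')\|-\chi\right|<\epsilon$$
for all conjugates $x'$ of $x$ over $K$, except for a proportion at most
$\epsilon$.}
\vspace{.1in}

March\'e and Maurin \cite{MM} proved that a curve over $\Qb$ in $(\C^*)^2$
which is not a torsion coset is tangent to torsion cosets at only finitely
many points. They proposed this as a case of a general principle of
Zilber--Pink type, that a tangency can take the place of an extra
codimension. The principle has been confirmed for curves in elliptic
surfaces \cite{CDMZ,UU}, in abelian schemes \cite{Ot}, and in split
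semiabelian varieties \cite{BCO}. All these results depend on a group law.
For non-exceptional maps there is none, and the Zilber--Pink problem is
posed in terms of periodic subvarieties \cite[Conjecture 1.4]{GNY2}.
Theorem 2 solves the corresponding tangency problem. We know no earlier
treatment of it. The closest results are the bounds for the height of such
intersections, for polynomials, in \cite{Ng,GN}. Theorem 2 makes no claim
about strictly preperiodic $W$.

The upper bound in Theorem 3 is of the kind that equidistribution of small
points \cite{BR,FR} provides; compare Huguin's estimate of multipliers
\cite{Hu}. For the lower bound one has to control the logarithmic poles of
$\log\|f'\|$. Szpiro and Tucker \cite{ST} did this for averages over all
preimages of a given point. For single Galois orbits of small points,
equidistribution with logarithmic poles is false in general \cite{Au}, and
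for preperiodic points it is tied to a conjecture of Ih \cite{BIR}. We avoid
this difficulty by estimating the energy of many Galois orbits together.

We write $[z,w]=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}\leq1$ for the chordal
distance. If $S$ is the set of conjugates over $K$ of an algebraic point
$z$, and $c\notin S$ is algebraic, then Liouville's inequality gives
\begin{equation}
\label{liou}
\frac1{|S|}\sum_{z'\in S}\log\frac1{[z',c]}\leq C(K,c)\,(1+h(z)).
\end{equation}
We first derive Theorems 1 and 2 from Theorem 3.
\vspace{.1in}

{\em Proof of Theorem 1}. Each equation has finitely many roots, so we may
discard finitely many $n$.
\vspace{.1in}

1. It is enough to treat algebraic coefficients. To see this, we use
induction on the transcendence degree. Let $L\subset\C$ be an algebraically
closed field of finite transcendence degree over which the theorem holds,
and let $f,g$ be defined over the function field $L(S)$ of a smooth affine
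curve $S$. We are free to shrink $S$ and to pass to finite covers. A
subscript $s$ denotes specialization at $s\in S$, and we arrange that it
preserves the degrees of $f$ and $g$.

Let $Y$ be the finite set consisting of the parabolic periodic points of $f$
and the critical values of $g$, and put $Z=g^{-1}(Y)$. We may assume that
the points of $Y\cup Z$ are defined over $L(S)$.

Suppose that $\zeta\in Z$ is a root of $f^n=g$ for infinitely many $n$. Then
$y=g(\zeta)$ is periodic. Choose an iterate $\varphi=f^m$ which fixes $y$
with a multiplier $\lambda$ that is either $1$ or not a root of unity. The
numbers $n$ in question form finitely many progressions $n=a+jm$, $j\geq0$.
Put $A=f^a$, and use local coordinates centered at $\zeta$ and $y$. For all
large $j$, the multiplicity of the root $\zeta$ is
\begin{equation}
\label{mult}
\ord(\varphi^j\circ A-g)=
\begin{cases}
\ord g,&\lambda=0,\\
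\min\{\ord A,\ \ord g\},&\lambda\neq0,1,\\
\min\{\ord(A-g),\ q\,\ord A\},&\lambda=1.
\end{cases}
\end{equation}
In the last case $q$ is defined by $\varphi(w)=w+bw^q+\ldots$, $b\neq0$, and
we used $\varphi^j(w)=w+jbw^q+\ldots$. In the last two cases the leading
terms can cancel for at most one $j$.

We choose $s\in S(L)$ with the following properties.

(a) Every parabolic periodic point of $f_s$ belongs to $Y_s$.

(b) The points of $Y\cup Z$ which are not preperiodic do not become
preperiodic at $s$.

(c) Distinct points in the orbits of the other points of $Y\cup Z$ remain
distinct. For each $\zeta$ and $a$ as above, the specialization falls under
the same case of (\ref{mult}), with the same right-hand side.

By \cite{MSS}, on a dense open subset of $S(\C)$ every indifferent cycle
continues holomorphically as an indifferent cycle, hence with constant
multiplier. So (a) holds there. The field $L$ is the algebraic closure of
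$\Q$ or of a function field of one variable. Thus $S(L)$ carries a Weil
height, which is unbounded in every non-empty open subset of $S(\C)$, and
it suffices to check (b) and (c) for all $s$ of large height. For (c) we
need finitely many non-zero elements of $L(S)$ to remain finite and
non-zero, and the non-constant multipliers $\lambda$ not to become roots of
unity. Both hold for large height. For (b), a point of positive canonical
height over $L(S)$ specializes to a point of positive canonical height when
the height of $s$ is large \cite[Theorem 4.1]{CS}. If a non-preperiodic
point has canonical height zero over $L(S)$, then $f$ is isotrivial
\cite{B2}. After a base change and a conjugation, both $f$ and this point
are then constant, and (b) is clear.

Now suppose that there are distinct multiple roots $z_i$ of $f^{n_i}=g$, with
$n_1<n_2<\ldots$. Extend the specialization at $s$ to the algebraic closure
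of $L(S)$. Except for at most one $i$, we have $f_s^{n_i}\not\equiv g_s$, and
the divisor of roots specializes to the divisor of roots. By the induction
hypothesis we may assume that all $z_i$ specialize to the same point $z$,
which is a multiple root of all the equations $f_s^{n_i}=g_s$. Then $g_s(z)$
is periodic. Either it is a critical value of $g_s$, or
$$(f_s^{n_1})'(z)=(f_s^{n_2})'(z)=g_s'(z)\neq0$$
and it is parabolic. In both cases $g_s(z)\in Y_s$, so $z=\zeta_s$ for some
$\zeta\in Z$. By (b) and (c), $f^{n_i}(\zeta)=g(\zeta)$ for all $i$, and for
large $i$ the roots $\zeta$ and $z$ have the same multiplicity. This is
impossible, because the root $z_i\neq\zeta$ also specializes to $z$.
\vspace{.1in}

2. Next we show that only finitely many multiple roots are preperiodic.
Let $F=(f,f)$, and let $\Gamma$ and $\Gamma_n$ be the graphs of $g$ and
$f^n$. If the claim fails, $\Gamma$ contains infinitely many preperiodic
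points of $F$, and then $\Gamma$ is preperiodic. For non-exceptional $f$ this
is \cite[Theorem 1.1]{GNY1}. An exceptional $f$ lifts to an endomorphism of
a group $G$, which is $\C^*$ or an elliptic curve. A component of the lift
of $\Gamma$ then contains infinitely many torsion points, so it is a torsion
coset of a connected subgroup of $G\times G$ \cite{La,Ra}. The lift of $F$
acts on the Lie algebra as a scalar and therefore preserves this subgroup.
So $\Gamma$ is preperiodic in this case too.

Thus $\mathcal C=\bigcup_{j\geq0}F^j(\Gamma)$ is an algebraic curve without
horizontal or vertical components, and $F(\mathcal C)\subset\mathcal C$. Take
$n$ so large that $\Gamma_n\not\subset\mathcal C$. Let $z$ be a preperiodic
multiple root of $f^n=g$ which is not a critical point of $g$.

Suppose that $f^j(z)$ is a repelling periodic point, of period $m$ and
multiplier $\lambda$. Let $u$ be a linearizing coordinate of $f^m$ at
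$f^j(z)$, and define the coordinate $v$ at $f^{j+n}(z)$ by $v\circ f^n=u$.
Then $F^m(u,v)=(\lambda u,\lambda v)$, and $\Gamma_n$ is the line $v=u$. The
functions $g$ and $f^n$ agree to first order at $z$ and have non-zero
derivative there. So along the germ $t\mapsto F^j(t,g(t))$ we have
$$\frac vu=\frac{v(f^j(g(t)))}{v(f^j(f^n(t)))}\to1,\quad t\to z.$$
This germ parametrizes a branch of $\mathcal C$ at the origin. The map $F^m$
permutes the finitely many such branches, so our branch is invariant under a
contraction $(u,v)\mapsto\lambda^{-l}(u,v)$. The contraction preserves $v/u$,
hence $v/u\equiv1$ on the branch. This contradicts
$\Gamma_n\not\subset\mathcal C$.

Therefore the orbit of $z$ enters the set $R$ of non-repelling periodic
points, which is finite by Fatou's theorem. Let $\ell(w)$ be the first time
at which the orbit of $w$ is in $R$. There are finitely many points
$(x,y)\in\mathcal C$ with $y\in R$; let $\ell_0$ bound the finite values of
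$\ell(x)$ at these points. Put $j=\ell(g(z))$. Then $F^j(z,g(z))$ is such a
point, so $\ell(z)\leq j+\ell_0$. If $j>0$, then $g(z)=f^n(z)$ gives
$\ell(z)=j+n$. So for $n>\ell_0$ we have $j=0$, and $z$ belongs to the finite
set $g^{-1}(R)$. This proves the claim.
\vspace{.1in}

3. It remains to consider $f$ and $g$ defined over a number field $K$, and a
multiple root $z$ which is neither preperiodic nor critical for $g$. Then $z$
is not critical for $f^n$. From
$$d^n\hh(z)=\hh(g(z))\leq(\deg g)\,\hh(z)+\const$$
we get $0<\hh(f^n(z))\leq B$ for large $n$, where $B$ depends only on $f$ and
$g$. Every conjugate $z'$ of $z$ over $K$ is a multiple root as well, so
$$\|(f^n)'(z')\|=\|g'(z')\|\leq\max_{\PP}\|g'\|.$$
Since $\chi>0$, Theorem 3 shows that $n$ is bounded. Theorem 1 follows.
\vspace{.2in}

{\em Proof of Theorem 2}. We will show that a suitable Galois conjugate of
the tangent space to $W$ is close to a coordinate subspace.
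\vspace{.1in}

1. We begin with equations for a periodic subvariety $W$ of codimension $k$.
By a theorem of Medvedev and Scanlon \cite{MS}, see also
\cite[Theorem 1.3]{GNY2}, $W$ is a component of an intersection of
hypersurfaces, each of which involves at most two coordinates. Let $I_0$ be
the set of coordinates that are constant on $W$. Divide the others into
classes $I_1,\ldots,I_m$ of coordinates that are pairwise algebraically
dependent on $W$. The projection $W_l$ of $W$ to the coordinates in $I_l$ is a
periodic point for $l=0$ and a periodic curve for $l>0$. The product of the
$W_l$ is irreducible, contains $W$, and lies in each of the hypersurfaces
above. So it equals $W$, and $m=r-k$.

Let $H\subset\PP\times\PP$ be an irreducible curve on which the coordinates
$x,y$ have positive degrees $\delta_1,\delta_2$, and put
$\rho(H)=\delta_2/\delta_1$. We need the following
\vspace{.1in}

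\noindent
{\bf Lemma 1}. {\em Let $f,g\in\Qb(z)$ be non-exceptional, of degree $d$.
Only finitely many curves $H$ with $1\leq\rho(H)<d$ are periodic under
$(f,g)$. They are defined over $\Qb$, and $\hh_g(y)=\rho(H)\hh_f(x)$ at their
algebraic points.}
\vspace{.1in}

Periodic curves are described algebraically in \cite{MS,Pa}. We give a direct
proof which, like \cite{GNY1}, rests on Levin's theorem
\cite[Theorem 1]{Le}. Let $f$ be non-exceptional, and let $D$ be a disc
centered on $J_f$. Consider holomorphic maps $\tau:D\to\PP$ with
$\tau^{-1}(J_f)=J_f\cap D$ and $\tau^*\mu_f=\alpha\mu_f$, where
$\alpha=\alpha(\tau)>0$. Levin's theorem says that a normal family of such
maps without constant limit functions is finite.

An iterate of $(f,g)$ induces a map $\varphi$ of degree $d^l>1$ on the
normalization of $H$, which therefore has genus at most $1$. The probability
measures $x^*\mu_f/\delta_1$ and $y^*\mu_g/\delta_2$ are both multiplied by
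$d^l$ under $\varphi^*$. Their difference is the Laplacian of a continuous
function $w$, and $w\circ\varphi=d^lw+\const$. Comparing oscillations, we see
that $w$ is constant. Thus $y^*\mu_g=\rho(H)\,x^*\mu_f$.

Fix $4d+4$ disjoint discs centered on $J_f$. The function $x$ has at most
$2\delta_1$ critical points, counting multiplicity. A component of the
preimage of a disc on which $x$ has degree $e\geq2$ contains at least
$e-1\geq e/2$ of them. So the degrees of all such components add up to at
most $4\delta_1$, and at least $4d\delta_1$ components are mapped
univalently. Since $\delta_2<d\delta_1$, on one of these $y$ covers at most a
quarter of the area of the sphere, counting multiplicity. We obtain a
function $\sigma=y\circ x^{-1}$ on one of our discs, with this bound on the
area and with $\sigma^*\mu_g=\rho(H)\mu_f$. It determines $H$.

Functions with this bound on the area form a normal family
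\cite[Ch.~6]{Ha}. If there were infinitely many curves, we would get distinct
$\sigma_\nu\to\sigma$ on one disc, with ratios $\rho_\nu\to\rho\geq1$.
Continuity of the potentials gives $\sigma^*\mu_g=\rho\mu_f$, so $\sigma$ is
not constant. On a small disc centered at a point of $J_f$ which is not
critical for $\sigma$, the maps $\tau_\nu=\sigma^{-1}\circ\sigma_\nu$ are
distinct, tend to the identity, and satisfy
$\tau_\nu^*\mu_f=(\rho_\nu/\rho)\mu_f$. Taking supports, we see that they
preserve $J_f$. This contradicts Levin's theorem.

Our finite set of curves is invariant under $\mathrm{Aut}(\C/\Qb)$, so the
curves are defined over $\Qb$. Finally, $h_1=\hh_f(x)/\delta_1$ and
$h_2=\hh_g(y)/\delta_2$ are Weil heights of the same degree on a curve. So
$|h_1-h_2|\leq\epsilon h_1+C(\epsilon)$ for every $\epsilon>0$. Both heights
are multiplied by $d^l$ under $\varphi$, and iteration gives $h_1=h_2$. The
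lemma is proved.

Now order each class $I_l$, $l>0$, so that the degrees of the coordinates on
$W_l$ do not decrease. Call the last index of each such class free, and let
$J\supset I_0$ be the set of the $k$ indices which are not free. For
$i\in J\setminus I_0$ let $i^+$ be the next index in its class. The projection
of $W$ to the coordinates $i,i^+$ is a periodic curve with $\rho\geq1$. The map
$(f_i^n,\mathrm{id})$ preserves periodicity and divides $\rho$ by $d^n$.
So there are integers $n_i\geq0$, curves $P_i$ from the finite sets of
Lemma 1, and periodic points $\zeta_i$, such that on $W$
\begin{equation}
\label{eqs}
x_i=\zeta_i\quad(i\in I_0),\qquad
(f_i^{n_i}(x_i),x_{i^+})\in P_i\quad(i\in J\setminus I_0).
\end{equation}

2. Suppose that the theorem is false. There are countably many subvarieties
over $\Qb$, so there is a sequence of pairs $(p,W)$ for which the conclusion
fails, and such that every proper subvariety of $V$ over $\Qb$ contains only
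finitely many terms $p$. We omit the index of the sequence and write
$p=(x_1,\ldots,x_r)$. Passing to a subsequence, we fix the ordered classes and
the curves $P_i$.

All $n_i$ tend to infinity. Otherwise $V$ would lie in one of the
hypersurfaces $\{(f_i^{n}(x_i),x_{i^+})\in P_i\}$, whose components are
preperiodic.

Write $\hh(x_i)$ for $\hh_{f_i}(x_i)$. We have $\hh(x_i)=0$ for $i\in I_0$,
and by Lemma 1
\begin{equation}
\label{hts}
\hh(x_{i^+})=\rho(P_i)\,d^{n_i}\,\hh(x_i),\quad i\in J\setminus I_0.
\end{equation}
Every coordinate on $V$ is an algebraic function of the coordinates in $J$.
Hence
$$\sum_{i=1}^r\hh(x_i)\leq C\Big(1+\sum_{i\in J}\hh(x_i)\Big)$$
outside a proper closed subset of $V$. Together with (\ref{hts}), this shows,
as in \cite{GN}, that the heights of the points $p$ are bounded, and that
$\hh(x_i)\to0$ for $i\in J$.

Each free coordinate $x_t$ is eventually not preperiodic. Otherwise the
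projection of $V$ to the coordinates $J\cup\{t\}$ is a hypersurface which
contains a Zariski dense sequence of points with canonical heights tending
to $0$. By \cite[Theorem 1.1]{GNY2}, such a hypersurface is preperiodic,
contrary to our assumption on $V$.

For $i\in J\setminus I_0$ put $y_i=f_i^{n_i}(x_i)$. By (\ref{hts}) we
eventually have $0<\hh_{f_i}(y_i)\leq B$ with a fixed $B$. No coordinate is
constant on $V$, so each coordinate of $p$, and therefore each $y_i$, takes
any given value only finitely many times. The orbits of the critical points
of $f_i$ contain finitely many points with height in $(0,B]$. Thus, after
discarding finitely many terms, we have the following. All $x_i$ and $y_i$ are
finite; $(f_i^{n_i})'(x_i)\neq0$; the curve $P_i$ is smooth at $(y_i,x_{i^+})$,
with a tangent which is neither horizontal nor vertical; and $V$ is smooth at
$p$, with local coordinates $x_j$, $j\in J$.
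\vspace{.1in}

3. Near $p$, the equations (\ref{eqs}) now express all coordinates as
holomorphic functions of the $r-k$ free ones. So $W$ is smooth at $p$, and its
tangent space is given by
\begin{equation}
\label{tan}
dx_i=0\quad(i\in I_0),\qquad
dx_i-\varepsilon_i\,dx_{i^+}=0\quad(i\in J\setminus I_0).
\end{equation}
Here $\varepsilon_i=b_i/(f_i^{n_i})'(x_i)$, where $b_i=dy_i/dx_{i^+}$ is
computed along $P_i$. On the tangent space to $V$ we have
$dx_{i^+}=\sum_{j\in J}a_{ij}\,dx_j$. Transversality means that the $k$ forms
in (\ref{tan}) are independent on this space. This is the condition
$\det(\mathrm{Id}-Q)\neq0$, where $Q_{ij}=\varepsilon_ia_{ij}$ for
$i\notin I_0$, and $Q_{ij}=0$ for $i\in I_0$.

The numbers $x_i$, $b_i$ and $a_{ij}$ are values of fixed rational functions at
points of bounded height, so their heights are bounded. Let the $f_i$ be
defined over a number field $K$, and choose $\gamma\in\mathrm{Gal}(\Qb/K)$ at
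random with respect to Haar measure. By (\ref{liou}) with $c=\infty$, there
is a constant $A$ such that all $|\gamma x_i|$, $|\gamma b_i|$ and
$|\gamma a_{ij}|$ are at most $A$ with probability at least $1/2$. By
Theorem 3, with probability tending to $1$,
$$\|(f_i^{n_i})'(\gamma x_i)\|\geq d^{n_i/4},\quad i\in J\setminus I_0.$$
For $\gamma$ with both properties,
$$|\gamma Q_{ij}|\leq A^2(1+A^2)\,d^{-n_i/4}\to0.$$
So eventually the algebraic number $\det(\mathrm{Id}-Q)$ has a conjugate close
to $1$, and it is not zero. This contradicts the choice of $(p,W)$ and proves
Theorem 2.
\vspace{.2in}

{\em Proof of Theorem 3}. Consider any sequence of pairs $(n,x)$ satisfying the
hypotheses, with $n\to\infty$. Let $X$ be a random conjugate of $x$ over $K$.
Then $X_j=f^j(X)$ is uniformly distributed on the set $S_j$ of conjugates of
$f^j(x)$. We need to prove that $n^{-1}\sum_{j<n}\log\|f'(X_j)\|\to\chi$ in
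probability. Constants $C$ depend only on $f$, $K$ and $B$, and
$\kappa\in(0,1]$ is a H\"older exponent of the potentials of $\mu$.
\vspace{.1in}

1. For a critical point $c$ and $T\geq1$ put
$w_c(z)=\log^+(e^{-T}/[z,c])$. It is enough to prove that
\begin{equation}
\label{A}
\frac1n\sum_{j<n}\E\,\phi(X_j)\to\int\phi\,d\mu
\quad\mbox{for every continuous }\phi,
\end{equation}
and that for every fixed $T$
\begin{equation}
\label{B}
\limsup_{n\to\infty}\ \frac1n\sum_{j<n}\E\min\{n,w_c(X_j)\}\leq Ce^{-\kappa T}.
\end{equation}

Indeed, $\log\|f'\|=\psi_T-\sum_cw_c$, where the sum is over the critical points
with multiplicity, and $\psi_T$ is continuous. The integrals
$\chi_T=\int\psi_T\,d\mu$ tend to $\chi$ as $T\to\infty$. Put
$\phi_l=|l^{-1}\sum_{i<l}\psi_T\circ f^i-\chi_T|$. For fixed $T$ and $l$,
$$\Big|\frac1n\sum_{j<n}\psi_T(X_j)-\chi_T\Big|\leq
\frac1n\sum_{j<n}\phi_l(X_j)+O(1/n).$$
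By (\ref{A}), the expectation of the right-hand side tends to
$\int\phi_l\,d\mu$, and this tends to $0$ as $l\to\infty$ by the ergodic
theorem. So the averages of $\psi_T$ tend to $\chi_T$ in probability. On the
other hand, if $0<\delta<1$ and $\sum_jw_c(X_j)\geq\delta n$, then also
$\sum_j\min\{n,w_c(X_j)\}\geq\delta n$. By (\ref{B}) this has probability at
most $Ce^{-\kappa T}/\delta+o(1)$. Taking $\delta$ small and then $T$ large
gives the theorem.
\vspace{.1in}

2. We collect the indices $j$ into blocks. The sets $S_j$ are disjoint, because
their canonical heights $d^j\hh(x)$ are distinct. Put $N_j=|S_j|$. Since
$N_{j+1}$ divides $N_j$, the numbers $N_j$ take at most $1+2\log_2n$ values not
exceeding $n^2$.

Consider only $j<n-\sqrt n$. If $N_j>n^2$, the single index $j$ is a block. For
$N\leq n^2$, the set of all such $j$ with $N_j=N$ is a block if it has at least
$\sqrt n$ elements. Only $O(\sqrt n\log n)$ indices $j<n$ belong to no block.
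Their contribution to (\ref{A}) is negligible. The same holds for (\ref{B}),
because the sets $S_j$ have bounded height and contain no critical points, so
$\E\,w_c(X_j)\leq C$ by (\ref{liou}).

Let $I$ be a block, and $N$ the common value of $N_j$ on it. Put
$$Z=\bigcup_{j\in I}S_j,\quad M=|Z|=|I|N,\quad
\eta=\frac1{n^2}+\frac{\log(nM)}M,\quad\Lambda=\min\{n,N\}.$$
Averaging over $j\in I$ and over $X$ is the same as averaging over $Z$. For
large $n$, the points of $Z$ have canonical height at most
$Bd^{-\sqrt n}\leq n^{-2}$. Either $M>n^2$, or $\sqrt n\,N\leq M\leq n^3$, and in
both cases
\begin{equation}
\label{small}
\frac\Lambda M\leq\frac1{\sqrt n},\qquad
\eta\leq\Lambda\eta\leq\frac{C\log n}{\sqrt n}.
\end{equation}
Let $\theta(s)$ be the proportion of the points $z\in Z$ with
$[z,c]\leq e^{-s}$. We apply the following
\vspace{.1in}

\noindent
{\bf Lemma 2}. {\em Let $n\geq2$, and let $Z$ be a
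$\mathrm{Gal}(\Qb/K)$-invariant set of $M\geq2$ points of canonical height at
most $n^{-2}$. With $\eta$ and $\theta$ as above, and for every Lipschitz
function $\phi$,}
\begin{gather}
\Big|\frac1M\sum_{z\in Z}\phi(z)-\int\phi\,d\mu\Big|\leq
C\,\mathrm{Lip}(\phi)\sqrt\eta,\label{L1}\\
\theta(s)\leq C(e^{-\kappa s}+\sqrt\eta),\quad s>0,\label{L2}\\
\theta(s)\leq\frac1M+C\sqrt{\eta/s},\quad s\geq s_0=2\log(2n^{2/\kappa}).
\label{L3}
\end{gather}

Inequalities (\ref{L1}) and (\ref{small}) give (\ref{A}) for Lipschitz $\phi$,
and hence for continuous $\phi$. The mean of $\min\{n,w_c\}$ over $Z$ equals
$\int_T^{T+n}\theta(s)\,ds$. All terms in (\ref{liou}) are non-negative, so
applying it to each $S_j$ we get $\theta(s)=0$ for $s>CN$. Thus for $n\geq T$
only $s\leq C\Lambda$ contribute. Using (\ref{L2}) for $s<s_0$ and (\ref{L3})
for $s\geq s_0$, we obtain
$$\int_T^{T+n}\theta(s)\,ds\leq
C\Big(e^{-\kappa T}+\sqrt\eta\,\log n+\frac\Lambda M+\sqrt{\Lambda\eta}\Big).$$
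By (\ref{small}) this is $Ce^{-\kappa T}+o(1)$, uniformly over the blocks.
This gives (\ref{B}).
\vspace{.1in}

3. It remains to prove Lemma 2. We follow the smoothing argument of Favre and
Rivera-Letelier \cite{FR}, but keep the energy of close pairs which the
smoothing removes.

For each place $v$ of $K$ let $G_v$ be the normalized Arakelov--Green function
of $f$, see \cite{B1} and \cite[Ch.~10]{BR}. The product formula gives
$$\sum_v\frac{[K_v:\Q_v]}{[K:\Q]}\sum_{z\neq w}G_v(z,w)=
\sum_{z\neq w}\big(\hh(z)+\hh(w)\big),$$
where $z,w$ run over $Z$. For all but finitely many $v$ we have $G_v\geq0$. For
every $v$, Baker's inequality \cite[Theorem 1.1]{B1} says that
$\sum_{z\neq w}G_v(z,w)\geq-C_vM\log M$ for any $M\geq2$ distinct points. So the
function $G$ that corresponds to the inclusion $K\subset\C$ satisfies
\begin{equation}
\label{energy}
\frac1{M^2}\sum_{z\neq w}G(z,w)\leq C\eta.
\end{equation}

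This function has the form $G(z,w)=-\log[z,w]+u(z)+u(w)$, where $u$ is
$\kappa$-H\"older. It satisfies $\Delta_zG=2\pi(\mu-\delta_w)$ and
$\int G(z,w)\,d\mu(z)=0$. Let $\nu$ be a probability measure with continuous
potential $U=\int G(\cdot,w)\,d\nu(w)$. Then
$$\mathcal E(\nu):=\iint G\,d\nu\,d\nu=\int U\,d(\nu-\mu)
=\frac1{2\pi}\int|\nabla U|^2\geq0,$$
and the Cauchy--Schwarz inequality gives
\begin{equation}
\label{cs}
\Big|\int\phi\,d(\nu-\mu)\Big|^2\leq\frac{\mathcal E(\nu)}{2\pi}\int|\nabla\phi|^2.
\end{equation}

Put $t=n^{-2/\kappa}$. Let $m_z$ be the image of the uniform probability
measure on $\{|\xi|=t\}$ under a rotation of the sphere taking $0$ to $z$. It is
supported within distance $t$ of $z$. Jensen's formula, applied with $z=0$,
shows that
$$\int\log[\xi,w]\,dm_z(\xi)\geq\log\max\{[z,w],t\}-t^2.$$
Using this twice, we obtain
$$\iint G\,dm_z\,dm_w\leq G(z,w)-\log^+\frac t{[z,w]}+Ct^\kappa,\quad z\neq w,$$
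and $\iint G\,dm_z\,dm_z\leq\log(1/t)+C$. Take $\nu=M^{-1}\sum_{z\in Z}m_z$.
Adding these inequalities and using (\ref{energy}), we get
\begin{equation}
\label{main}
\mathcal E(\nu)+\frac1{M^2}\sum_{z\neq w}\log^+\frac t{[z,w]}\leq C\eta.
\end{equation}
Both terms on the left are non-negative.

Replacing the mean of $\phi$ over $Z$ by $\int\phi\,d\nu$ changes it by at most
$t\,\mathrm{Lip}(\phi)$, and $t\leq t^\kappa\leq\sqrt\eta$. So (\ref{L1})
follows from (\ref{cs}) and (\ref{main}).

To get (\ref{L2}), put $a=e^{-s}+t$. Choose $0\leq\phi\leq1$, with Dirichlet
integral at most $C$, which equals $1$ within distance $a$ of $c$ and vanishes
beyond distance $2a$. Then $\theta(s)\leq\int\phi\,d\nu$, while
$\int\phi\,d\mu\leq Ca^\kappa$ because $\mu$ has $\kappa$-H\"older potentials.
Now (\ref{cs}) and (\ref{main}) give (\ref{L2}).

Finally, let $s\geq s_0$ and $q=M\theta(s)$. Any two of the $q$ points within
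distance $e^{-s}$ of $c$ satisfy $[z,w]\leq2e^{-s}\leq te^{-s/2}$. The second
term in (\ref{main}) then gives $q(q-1)s/2\leq C\eta M^2$, which implies
(\ref{L3}). This completes the proof of Lemma 2 and of the three theorems.

\end{document}
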